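\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\p}{\partial}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}
\title{The Thirteen Local Bifurcations of\\ Gradient Flows with Four Parameters.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that generic four-parameter families of gradient vector fields have exactly thirteen local bifurcations, up to fiber topological equivalence and reversal of time. This establishes the finiteness predicted by Thom, previously known for at most three parameters. In particular, the parabolic umbilic has a single generic gradient unfolding.

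The proof identifies every separatrix connection near an umbilic as a perturbation of a straight orbit of a quadratic gradient field. This includes connections that end at degenerate rest points, and connections whose ends escape to infinity under rescaling.
\end{abstract}

\tableofcontents

\section{Overview.}

Thom's seven elementary catastrophes classify generic families of functions with at most four parameters. He intended them as a list of the bifurcations of gradient flows \cite{Th}, but a flow also depends on the metric. This article determines the list for flows.

\subsection{Summary of Results.}

A \emph{family of gradients} is a family $X_\mu=-\grad_{g_\mu}f_\mu$ on a manifold, where the function and the metric depend smoothly on $\mu\in\R^4$. Equivalence, generic germs and their labels are defined in \S1.2.

\begin{theorem}\mbox{}
\begin{description}
\item[(1) \textsc{(Genericity)}] For a residual set of families of gradients, the germ at every degenerate zero is generic. A small perturbation of a generic germ has a generic germ with the same label at a nearby point.
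\item[(2) \textsc{(Classification)}] Two generic germs are equivalent if and only if they have the same label. There are thirteen labels, and all of them occur:
\[
A_2,\ A_3,\ A_4,\ A_5;\qquad E,\ H_1,\ H_2,\ H_3;\qquad E',\ E'',\ H_{12},\ H_{23};\qquad P.
\]
\item[(3) \textsc{(The parabolic umbilic)}] In particular, every generic germ whose potential has a singularity $D_5$ is equivalent to
\[
-\begin{pmatrix}2&1\\1&1\end{pmatrix}\nabla\big(xy^2+x^4+cx^3+bx^2+ax+py\big).
\]
\end{description}
\end{theorem}

Sections 2--4 show that a generic umbilic keeps its type under deformations that preserve the label. Section 5 deduces the Theorem.

\subsection{Basics of Gradient Bifurcations.}

\subsubsection{Equivalence.}
By the reduction theorem \cite{AAIS}, the germ of a family is topologically the product of a standard saddle with its restriction to a center manifold. As is customary, we discard the saddle and compare the restrictions. They may be taken of class $C^k$ for any finite $k$, and we fix $k\geq10$.

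An isolated zero of a gradient field on a line or plane has arbitrarily small \emph{blocks}. These are intervals, or discs with corners, which contain no other complete orbit, whose sides are transverse to the field, and whose corners are touched by orbits only from outside.

Two germs are \emph{equivalent} if, for small blocks $\mathcal B,\mathcal B'$, there are a germ of homeomorphism $\eta$ of $(\R^4,0)$ and, for each small $\mu$, a homeomorphism $\mathcal B\to\mathcal B'$ taking the oriented orbits of $X_\mu$ to those of $X'_{\eta(\mu)}$. We also identify $X$ with $-X$. This is \emph{fiber}, or \emph{weak}, topological equivalence, the relation of the three-parameter classification. The homeomorphisms $\mathcal B\to\mathcal B'$ need not be continuous in $\mu$, and we make no claim about the finer relation in which they are.

\subsubsection{Cubic forms on a Euclidean plane.}\label{cubics}
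An \emph{axis} of a cubic form $C$ is a line through the origin which is invariant under $\grad C$. In orthonormal coordinates in which the axis is $v=0$,
\begin{equation}\label{axis}
C=\tfrac13\alpha u^3+\tfrac12\lambda uv^2+\tfrac13nv^3 .
\end{equation}
Put $C_\kappa=\frac13u^3+\frac12\kappa uv^2$ and $C_\infty=uv^2$. Up to isometries and scaling, these are the forms with a mirror symmetry. We call $C_{-2},C_0,C_1,C_2,C_\infty$ \emph{exceptional}. We shall see in \S5.1 that the other nonzero forms fall into five \emph{walls},
\[
\begin{array}{llll}
E': & C_\kappa,\ -2<\kappa<0; & E'': & C_\kappa,\ \kappa<-2;\\[2pt]
H_{12}: & \frac13u^3+\frac12uv^2+\frac13nv^3,\ n>0; & H_{23}: & u^3+nv^3,\ 0<n<1;\\[2pt]
P: & \frac12uv^2+\frac13nv^3,\ n>0,
\end{array}
\]
and four \emph{chambers}. The chamber $E$ consists of the remaining forms with three real linear factors. A remaining form with one real factor lies in $H_1$ if it has one axis, in $H_2$ if it has three axes and $\alpha\lambda>0$ for each, and in $H_3$ otherwise.

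\subsubsection{Generic germs.}
A germ is \emph{generic} if $f_\mu$ is a versal unfolding of $A_2,\dots,A_5$, $D_4^\pm$ or $D_5$, and the following holds in the last two cases. Let $C$ be the cubic part of $f_0$ on the kernel of its Hessian, which is a Euclidean plane. Then $C$ is not exceptional. Moreover, the $D_4$ points of the family form a curve, and if a $D_4$ germ has $C$ on a wall, the cubic forms along this curve cross the wall transversally.

The \emph{label} of a generic germ is $A_j$, or the chamber or wall containing $C$. The label $P$ corresponds to $D_5$.

\subsubsection{Earlier work.}
Guckenheimer \cite{Gu} observed that the unfolding of a potential does not determine that of its gradient. The dependence of a single phase portrait on the metric was studied by Shafer \cite{Sh}. Vegter \cite{Ve} and Khesin \cite{K1,K2} treated three parameters, where there are seven types; see \cite{JKS} for a recent account. In our notation they are $A_2,A_3,A_4,E,H_1,H_2,H_3$. Arnold \cite{Ar} reports Khesin's finding that four parameters give at least thirteen types, and records the finiteness of their number as unproved. We know of no later solution.

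The new part of the Theorem is thus the upper bound. The earlier cases and the lower bound are reproved along the way. Related work includes the global theory for two parameters \cite{CP}, connections near Lagrangian singularities \cite{Ma}, and the classification in \cite{JP}, which uses a different equivalence relation.

\subsection{Connections near an Umbilic.}

A zero of the planar fields below has finitely many hyperbolic and parabolic sectors. A \emph{separatrix} is an orbit bounding a hyperbolic sector, and a \emph{connection} is an orbit which is a separatrix at both ends. Singularity theory locates the degenerate zeros, so the problem is to locate the connections. We proceed in three steps.

\medbreak
\noindent\textsc{Step 1.} \textit{The models.} Rescaling turns the family into the gradient of a cubic polynomial. Chicone \cite{Ch} showed that saddle connections of such fields are straight. We need this also for degenerate ends and for ends at infinity, and we give a proof covering these cases.

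\medbreak
\noindent\textsc{Step 2.} \textit{The splitting function.} Every connection is close to a straight model orbit, and is detected by one equation. For $D_5$, up to five zeros escape to infinity under rescaling. They lie on slow invariant curves, which we construct as a center manifold in the manner of \cite{DR,KS}. The equation then involves only these curves, however the distant zeros bifurcate.

\medbreak
\noindent\textsc{Step 3.} \textit{The isotopy.} As the metric varies, we follow the solutions of this equation by an isotopy of the blown-up parameter space. The isotopy preserves the discriminant and descends to $\R^4$.

\section{Umbilics I: Normal Forms and Quadratic Models.}

This section states the proposition to be proved in sections 2--4, and carries out Step 1.

\subsection{Statement of the Deformation Theorem.}

Consider a generic germ of corank two. By the splitting lemma and the uniqueness of versal unfoldings \cite{AGV}, we may assume, after reversing time if necessary, that $f_\mu$ is the sum of
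\begin{equation}\label{F}
F=xy^2+py+ax+bx^2+\begin{cases}\pm x^3&(D_4^\pm),\\ cx^3+x^4&(D_5),\end{cases}
\qquad\mu=(a,b,p,c),
\end{equation}
and a nondegenerate quadratic form in the other variables. Call $L=\{a=b=p=0\}$ the \emph{umbilic line}.

The center manifold is a graph over $(x,y,\mu)$. The restricted field vanishes on $\{F_x=F_y=0\}$, and $F_x,F_y$ can replace $a,p$ as coordinates. By Hadamard's lemma,
\begin{equation}\label{normal}
X_\mu=-M(x,y,\mu)\nabla F
\end{equation}
for a $C^k$ matrix $M$. For $\mu\in L$, the quadratic part of $X_\mu$ is minus the gradient of the cubic part of $F$, taken in the metric induced on the $(x,y)$-plane at the origin. The two partial derivatives of this cubic are linearly independent. Hence $G(c):=M(0,0,(0,0,0,c))$ is the inverse matrix of that metric.

We call any family (\ref{normal}) with $G(c)$ symmetric and positive definite a \emph{normal family}. Genericity and labels make sense for normal families, and $F$ decreases along their nonconstant orbits.

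\begin{proposition}\label{main}
Let $X_t=-M_t\nabla F$ be a $C^k$ path of generic normal families with the same label. Then $X_t$ is equivalent to $X_0$ for all small $t$.
\end{proposition}

Individual flows will be compared by the following standard principle.

\begin{lemma}\label{portrait}
Consider a path of fields from normal families, in a common block. Suppose that the zeros do not merge, and move continuously together with their sectors. Suppose also that either no field of the path has a connection, or each has exactly one. Then all these flows are topologically equivalent.
\end{lemma}
\begin{proof}
A separatrix which is not a connection crosses a side of the block or enters the interior of a parabolic sector. Both behaviors persist under perturbation. A limit of connections is a chain of connections, hence here a single connection. So the set of times at which two given separatrices coincide is closed. These finitely many sets are disjoint, and therefore the same pair coincides throughout.

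It follows that the plane graph formed by the zeros, the separatrices and the boundary of the block, with its corners, changes by an isotopy. There are no closed orbits, polycycles or elliptic sectors, so this graph determines the flow \cite{ALGM}.
\end{proof}

For small $\mu$ the graph does not depend on the choice of a small block. Neither, then, does the notion of equivalence.

\subsection{Straightness of Connections.}

For the rest of this section, $Q$ is a polynomial of degree three on a Euclidean plane, and we study the field $-\grad Q$. We assume that the cubic part $C$ has no repeated factor or lies in $P$, and that $Q$ is not a translate of $C$ plus a constant. Then the Hessian is nonzero at every zero of the field. There are at most four zeros counted with multiplicity, and at most three if $C\in P$.

Restricting $Q$ to the line through two zeros $A\neq B$ gives
\begin{equation}\label{chord}
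\Hess_AQ\,(B-A,B-A)=6\big(Q(B)-Q(A)\big).
\end{equation}
An orbit \emph{leaves $A$ strongly} if $\Hess_AQ$ has exactly one negative eigenvalue and the orbit lies in the corresponding strong unstable manifold. \emph{Arriving strongly} is defined by reversing time.

\begin{lemma}\label{cone}
Let $(u,v)$ be orthonormal coordinates. If an orbit leaves a zero strongly and $Q_{uv}\le0$ on an initial half-orbit, then $\dot u\dot v\ge0$ there. If an orbit arrives strongly and $Q_{uv}\ge0$ on a final half-orbit, then $\dot u\dot v\geq0$ there.
\end{lemma}
\begin{proof}
The velocity solves $\dot\xi=-(\Hess Q)\xi$. When $Q_{uv}\le0$, this equation preserves the closed cone $\xi_u\xi_v\ge0$ in forward time.

As $\tau\to-\infty$, the direction of the velocity tends to the eigenline of the smaller eigenvalue, which is a hyperbolic attractor of the limiting projectivized equation. Fix a direction in the cone other than the second eigenline, and transport it from time $\tau_0$ to time $\tau$. As $\tau_0\to-\infty$, the result tends to the direction of the velocity at time $\tau$. This proves the first claim, and the second follows on replacing $Q$ by $-Q$.
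\end{proof}

\begin{lemma}\label{straight}
An orbit $\gamma$ which leaves $A$ strongly and arrives at $B$ strongly is straight.
\end{lemma}
\begin{proof}
Use coordinates (\ref{axis}), so that $Q_{uv}=\lambda v+\mathrm{const}$. If $\lambda\ne0$, then $Q_v$ is constant on the line $Q_{uv}=0$. This line is thus invariant or crossed in one direction only. In every case $Q_{uv}$ changes sign at most once along $\gamma$. After replacing $v$ by $-v$ if necessary, Lemma \ref{cone} gives $\dot u\dot v\ge0$ on all of $\gamma$. So the velocity stays in one closed quadrant.

Suppose that $\gamma$ is not straight. Then $B-A$ lies in the open quadrant, and all tangent directions of $\gamma$, including the limiting ones, make an acute angle with $B-A$. By a similarity, choose new coordinates $(x,y)$ with $A=(-1,0)$ and $B=(1,0)$. Then $\gamma$ is a graph over $-1<x<1$, and $Q_y(x,0)=\beta(x^2-1)$ for a constant $\beta$, which we may take $\geq0$.

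If $\beta=0$, the line $y=0$ is invariant and $\Hess_AQ$ is diagonal. The initial direction of $\gamma$ is then horizontal, so the strong unstable manifold of $A$ lies in this line, a contradiction.

If $\beta>0$, then $Q_{xy}(A)<0<Q_{xy}(B)$. The eigenline of the smaller eigenvalue at $A$ and that of the larger eigenvalue at $B$ therefore have positive slope. So $\gamma$ starts in $y>0$ and ends in $y<0$. This is impossible, because $\dot y=\beta(1-x^2)>0$ on the chord.
\end{proof}

If an axis has $\lambda\ne0$, we may assume $\lambda>0$, and a translation gives \emph{adapted coordinates} in which
\begin{equation}\label{adapted}
Q=U(u)+\tfrac12\lambda uv^2+\tfrac13nv^3+qv .
\end{equation}
The only line parallel to the axis which can be invariant is $v=0$, and it is invariant exactly when $q=0$. A form in $P$ has one \emph{null axis}, on which $\alpha=0$. There $\lambda n\ne0$ and $\deg U'\le1$.

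\begin{lemma}\label{infinity}
Use coordinates adapted to a null axis. Let $\gamma$ be an orbit along which, in negative time, $u\to+\infty$ and $v$ stays bounded.
\begin{description}
\item[(a)] If $q=0$, then $\gamma$ lies in $v=0$.
\item[(b)] If $q\neq0$, then $\gamma$ lies in the forward invariant half-plane $qv<0$, and does not arrive strongly at any zero. Moreover, the Hessian at every zero has a positive eigenvalue.
\end{description}
\end{lemma}
\begin{proof}
We have $\dot v=-(\lambda u+nv)v-q$. Since $\lambda u+nv\to+\infty$, boundedness of $v$ in negative time forces $v\equiv0$ when $q=0$. When $q\ne0$, it forces $v\to0$ and $qv<0$. Also $\dot v=-q$ on $v=0$, so the half-plane is forward invariant and there are no zeros on its boundary.

Say $q>0$, so that $Q_{uv}=\lambda v<0$ on $\gamma$. If $\gamma$ arrived strongly, Lemma \ref{cone} would give $\dot u\dot v\le0$ everywhere. The velocity would stay in one quadrant, necessarily $\dot u\le0\le\dot v$. This contradicts $v<0$ together with $v\to0$ in negative time.

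Finally, $\dot u=-U'-\frac12\lambda v^2$ shows that the constant $U''$ is $\ge0$. At a zero the Hessian thus has $Q_{uu}\geq0$ and $Q_{uv}\ne0$.
\end{proof}

By the symmetry $(u,v,\tau)\mapsto(-u,-v,-\tau)$, there is a corresponding statement for orbits with $u\to-\infty$ in positive time. For $q\ne0$ these lie in $qv>0$.

\subsection{Segments.}

\begin{definition}
A \emph{segment} of $Q$ is a straight orbit on which the second derivative of $Q$ in the normal direction is $\ge0$ at the beginning and $\le0$ at the end. Its ends must be zeros, except that an orbit parallel to a null axis may have ends at infinity.
\end{definition}

\begin{lemma}\label{segments}
$Q$ has at most one segment. It is of one of three kinds.
\begin{description}
\item[Ordinary:] $\lambda\neq0$, and $Q$ has at most one degenerate zero, which is a fold $A_2$.
\item[Cuspidal:] one end is a topological saddle of type $A_3$, and the other is nondegenerate. Here $n=0$ and $\alpha\lambda<0$.
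\item[Doubly folded:] both ends are folds. Here $\lambda=0$.
\end{description}
\end{lemma}
\begin{proof}
A segment lies on an invariant line, which is parallel to an axis. If $\lambda=0$, the invariance gives $Q=U(u)+W(v)$. The normal derivative $W''$ is then constant on the segment, hence zero. So the line passes through a double root of $W'$, and both ends are folds.

If $\lambda>0$, use (\ref{adapted}). The segment is a component $(u_B,u_A)$ of $\{U'>0\}$ in the line $v=0$, with
\[
u_B\le0\le u_A .
\]
Its finite ends are simple roots of $U'$, and $U'$ has no other roots. An end is degenerate exactly when it is at $u=0$. It is then a fold if $n\ne0$. If $n=0$, eliminating $u$ leaves $-\lambda^2v^4/(8U''(0))+\cdots$, which gives a topological saddle $A_3$. In this case the axis is not null, and $U'>0$ between two roots, so $\alpha<0$. The assertions about the other zeros follow from the bound on the total multiplicity.

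For uniqueness, the above shows that two segments cannot be parallel. Their lines would thus meet at a zero, which is an end of both. The Hessian at an end has distinct eigenvalues, so the lines are orthogonal. By (\ref{axis}), two orthogonal axes both have $\lambda=0$. Both normal derivatives then vanish at the common end, and so does the Hessian, a contradiction.
\end{proof}

\section{Umbilics II: the Splitting Function.}

We return to the path $X_t$ of Proposition \ref{main}, and carry out Step 2. The plane is given the metric $G(0)^{-1}$ of $X_0$, and $C$ is the cubic part of $F$ at $\mu=0$. For invariant manifolds and their dependence on parameters we refer to \cite{HPS}.

\subsection{The Rescaling.}

Let $\Sp=\{a^2+b^4+p^2=1\}$. Blow up the umbilic line by writing
\[
\mu=(s^2a,\,sb,\,s^2p,\,c),\qquad \sigma=(a,b,p)\in\Sp,\quad s\ge0 .
\]
Let $\Pi$ be the space of the $(\sigma,s,c)$ with $s,c$ small. We identify $\Sp$ with $\{s=c=0\}$. The rescaled field $s^{-2}X_{t,\mu}(sz)$, where $z=(x,y)$, extends to $s=0$ as a $C^k$ function of all variables. At $s=c=t=0$ it is $-\grad Q_\sigma$, where
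\[
Q_\sigma=C+bx^2+ax+py
\]
is a polynomial of the kind considered in section 2. For $D_5$, the rescaled potential is $Q_\sigma+cx^3+sx^4$.

\subsection{Confinement and the Slow Curves.}

We work in unscaled coordinates, with $r=|z|$. For $D_4$ put $N=\{r\le Ks\}$. For $D_5$, take linear coordinates (\ref{axis}) for the null axis, with $\lambda>0$, and put
\[
N=\{r\le Ks\}\cup\{|v|\le\theta_0|u|\}.
\]
We choose $\theta_0$ small, then $K$ large, and then $r_0$, $\mu$ and $t$ small. The block is taken inside $r\le r_0$.

\begin{lemma}\label{confine}
Every orbit joining two zeros in the block lies in $N$. For $D_5$, it satisfies $|\dot v|<|\dot u|$ wherever $|u|\ge2Ks$. A connection cannot end at a zero with $u\ge2Ks$, $u\neq0$, or begin at one with $u\le-2Ks$, $u\ne0$.
\end{lemma}
\begin{proof}
Let $Y=-\grad C$. On $Ks\le r\le r_0$ we have $|X-Y|\le\varepsilon r^2$ and $|DX-DY|\le\varepsilon r$, with $\varepsilon$ as small as we please. Now
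\[
Y(r^2)=-6C,\qquad Y(Y(r^2))=6|\grad C|^2 .
\]
So outside $N$ there are no zeros, and $r^2$ is strictly convex along orbits of $X$.

On the sides of the half-cone $u>0$, the field points into $N$ and $C>0$. On the sides of the half-cone $u<0$, it points out and $C<0$. Hence $\dot r\ge0$ wherever an orbit leaves $N$, and $\dot r\le0$ wherever it enters. By convexity, an orbit which leaves $N$ does not return.

In the half-cone $u>0$, outside the disc, $-DX/(\lambda u)$ is close to $\operatorname{diag}(0,1)$. The condition $|\dot v|\ge|\dot u|$ therefore persists in negative time, and $|\dot v|$ grows. An orbit satisfying it at a point with $u\geq2Ks$ leaves through a side of the cone in negative time, while $u$ changes by a factor $1+O(\theta_0)$. Such an orbit cannot join two zeros.

Finally, a zero in this region has a nearly vertical strong stable direction. An orbit arriving with $|\dot v|<|\dot u|$ is thus interior to a parabolic sector. The half-cone $u<0$ is treated by reversing time.
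\end{proof}

For $D_5$, introduce the variables
\[
\theta=y/x,\quad x,\quad \bar a=a/x^2,\quad \bar b=b/x,\quad\bar p=p/x^2,\quad c,\quad t,
\]
where $a,b,p$ are unscaled. Put
\[
(N_1,N_2)=M_t\cdot\big(\theta^2+\bar a+2\bar b+3c+4x,\ 2\theta+\bar p\big).
\]
The field $X/x$ becomes the $C^k$ system
\[
\theta'=-N_2+\theta N_1,\quad x'=-xN_1,\quad
\bar a'=2\bar aN_1,\quad\bar b'=\bar bN_1,\quad\bar p'=2\bar pN_1,\quad c'=t'=0 .
\]
Its linear part at the origin has one negative eigenvalue, in the $\theta$-direction, and all its other eigenvalues vanish. Fix a center manifold $\theta=\Psi(x,\bar a,\bar b,\bar p,c,t)$. It contains every orbit which stays near the origin for all negative time.

We obtain two locally invariant \emph{slow curves} $y=x\Psi$, one in each half-cone, outside the disc. They contain all zeros in these regions. The right one contains every negative half-orbit in its region, and the left one every positive half-orbit. After rescaling, they are given by
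\begin{equation}\label{slow}
y=x\,\Psi(sx,\ a/x^2,\ b/x,\ p/x^2,\ c,\ t),\qquad (a,b,p)\in\Sp .
\end{equation}
This is $C^k$ up to $s=0$. At $s=c=t=0$, the right-hand side and its first derivatives in $(a,b,p)$ stay bounded as $|x|\to\infty$.

\subsection{The Equation for Connections.}

From now on we use rescaled coordinates. Fix $\sigma_0\in\Sp$, and enlarge $K$ so that the zeros of $Q=Q_{\sigma_0}$ lie in $r<K/2$. For nearby parameters, each zero is either close to a zero of $Q$ or \emph{far}, meaning that it lies in $|u|>2K$.

Suppose that $Q$ has a segment $\gamma$. Let $\tilde\Pi$ consist of the points of $\Pi$ near $\sigma_0$, together with a choice of a zero near each finite end of $\gamma$. By the openness of versality and weighted homogeneity, $\tilde\Pi$ is a manifold with boundary $\{s=0\}$, and its projection to $\Pi$ has the following normal forms.

\begin{itemize}
\item A fold end contributes a coordinate $w$, and the projection is $\varphi=w^2$. For two folds, $(\varphi_A,\varphi_B)$ are coordinates on $\Sp$.
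\item For a cusp there are coordinates $(\varphi_1,\varphi_2)$ on $\Sp$, and $\varphi_2=-w^3-\varphi_1w$.
\end{itemize}

(For $D_5$ only a single fold occurs. There $d\varphi|_{\Sp}\neq0$, because the linear terms of $Q_\sigma$ vary freely.) In each case $\p_w$ moves the chosen zero along the kernel of its Hessian.

Call a point of $\tilde\Pi$ with $s>0$ \emph{admissible} if no chosen zero is a hyperbolic source or sink, and if there is a far zero on each side on which $\gamma$ has an infinite end. The first condition reads $w\ge0$ at a fold, and $\varphi_1+3w^2\ge0$ at a cusp.

Take a line normal to $\gamma$ at an interior point, with coordinate $v$. Let $v^+$ be the point where it is met by the strong unstable manifold of the zero chosen near the beginning of $\gamma$. If the beginning is at infinity, use the forward continuation of the right slow curve instead. Define $v^-$ similarly from the end of $\gamma$. The \emph{splitting function}
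\[
\Sigma=v^+-v^-
\]
is a $C^{k-1}$ function of $t$ and the point of $\tilde\Pi$. It vanishes at the base point.

\begin{proposition}\label{equation}
Consider parameters near $\sigma_0$ with $s>0$, and small $t$. If $Q$ has no segment, there are no connections. If it has a segment, the connections correspond exactly to the admissible solutions of $\Sigma=0$, and each field has at most one.
\end{proposition}
\begin{proof}
An admissible solution gives a connection. At a finite end, the strong manifold of an admissible zero consists of separatrices. At an infinite end, the slow curve leads to the nearest far zero. It is a separatrix there, because the transverse direction is contracting on the right and expanding on the left.

Conversely, let $\gamma_j$ be connections with $(\sigma_j,s_j,c_j,t_j)\to(\sigma_0,0,0,0)$. By Lemma \ref{confine}, $\gamma_j$ lies in a fixed disc, except possibly for an initial piece on the right slow curve and a final piece on the left one. A subsequence therefore converges to a chain of orbits of $-\grad Q$, along which $Q$ decreases. We show that the chain is a single segment.

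\smallbreak
\noindent\textsc{Case 1}: \emph{the ends of $\gamma_j$ converge to zeros $A,B$.}
If $A=B$, then $\gamma_j$ shrinks to $A$, and so lies on a one-dimensional center manifold. Both of its ends have a transverse eigenvalue of the same sign. At one of them $\gamma_j$ is then interior to a parabolic sector, a contradiction.

Thus $A\ne B$, and $\Hess_AQ$ has a negative eigenvalue by (\ref{chord}). It is not negative definite, since a source has no separatrices. All outgoing separatrices of zeros near $A$ are therefore strong, and the chain leaves $A$ strongly. Likewise it arrives at $B$ strongly. By (\ref{chord}), every intermediate zero is a hyperbolic saddle. Each orbit of the chain is then a segment by Lemma \ref{straight}, and Lemma \ref{segments} leaves room for only one.

\smallbreak
\noindent\textsc{Case 2}: \emph{$\gamma_j$ begins at a far zero.}
By (\ref{slow}), Lemma \ref{infinity} applies to the first orbit of the chain. No zero of the chain is a hyperbolic sink, since $\gamma_j$ would otherwise end at a sink.

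Suppose $q\ne0$. The chain stays in $qv<0$, so it cannot end on the left slow curve, and it ends at a zero. Let $Z$ be its first zero. The Hessian at $Z$ has a positive eigenvalue. If $Z$ is also the last zero, the chain arrives there strongly, as in Case 1. Otherwise $Z$ is a hyperbolic saddle by (\ref{chord}), and the same is true. This contradicts Lemma \ref{infinity}.

So $q=0$, and the first orbit is a segment. If the chain had further orbits, its last one would be a second segment. This follows from the argument of Case 1 if the chain ends at a zero, and from Lemma \ref{infinity}(a) with time reversed if it ends at infinity. Hence there are no further orbits.

\smallbreak
The case of a far end is symmetric. We conclude that for large $j$, $\gamma_j$ comes from an admissible solution of $\Sigma=0$. There is more than one admissible choice of zeros only near a cusp, and two different zeros cannot be joined to the same separatrix at the other end. So there is at most one connection.
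\end{proof}

\subsection{The Derivative of the Splitting Function.}

Vary $Q$ to $Q+\varepsilon R$, where $\deg R\le2$. Modulo constants, translations and scaling, $R$ defines a tangent vector to $\Sp$. Suppose $\lambda>0$, and use adapted coordinates. The first variation $V(u)$ of an orbit near $\gamma$ satisfies
\[
U'V'=\lambda uV+R_v(u,0).
\]
With $\rho(u)=\exp\big(-\int_0^u\lambda u\,du/U'\big)$, this reads $(\rho V)'=\rho R_v/U'$.

The variations of the two curves defining $\Sigma$ are bounded near their respective ends. At infinity this follows from (\ref{slow}). The weight $\rho$ tends to zero at a hyperbolic end and decays exponentially at an infinite end. At a degenerate end it equals $1$, and $V$ is the normal displacement of the zero. So if a degenerate end is kept fixed, we obtain the Melnikov formula
\begin{equation}\label{melnikov}
d\Sigma=\text{const}\cdot\int_{u_B}^{u_A}\frac{\rho(u)\,R_v(u,0)}{U'(u)}\,du,\qquad\text{const}\ne0 .
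\end{equation}
Taking $R=0$ and moving a degenerate end along the $v$-axis gives
\begin{equation}\label{dw}
\p_w\Sigma\neq0 .
\end{equation}
This last conclusion also holds when $\lambda=0$, where $\rho\equiv1$.

\begin{lemma}\label{xi}
Suppose that $\gamma$ is ordinary. Near $\sigma_0$ there is a smooth vector field $\xi$ on $\Pi$ such that:
\begin{description}
\item[(a)] $\xi$ is tangent to $\{s=0\}$, and $\xi c=0$ there;
\item[(b)] along its orbits in $\{s>0\}$, all zeros persist with their multiplicities;
\item[(c)] it lifts to $\tilde\Pi$, and $\xi\Sigma\ne0$.
\end{description}
\end{lemma}
\begin{proof}
We first choose $R$ so that the fold of $Q$, if there is one, persists to first order, and so that (\ref{melnikov}) is nonzero.

If an end of $\gamma$ is a fold, it lies at the origin, and we take $R=uv$. This fixes the zero and, to first order, the determinant of its Hessian. Moreover $R_v=u$ has constant sign on $\gamma$.

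Otherwise take $R=v+\beta u$. A fold off the line has $Q_{uv}=\lambda v\ne0$, so the kernel of its Hessian is not vertical. We choose $\beta$ so that $dR$ vanishes on this kernel.

For $D_4$, extend the resulting vector to a field on $\Sp$ which annihilates the defining function $\varphi$ of the fold, if there is one. This field satisfies (a)--(c).

For $D_5$ we must also preserve the far zeros. They correspond, with multiplicities, to the large roots of
\begin{equation}\label{poly}
4x^2(a+2bx+3cx^2+4sx^3)+p^2 .
\end{equation}
Put $m=2$ if $b\ne0$ at $\sigma_0$, and $m=3$ if $b=0$. In the second case $a\ne0$, since $xy^2+py$ has no segment, and $Q$ has no degenerate zero. We then use $R=y$ in place of the choice above. Its normal derivative along $\gamma$ is a nonzero constant, because no axis is orthogonal to the null axis.

At $\sigma_0$ the polynomial (\ref{poly}) has degree $5-m$. By the implicit function theorem it factors smoothly as a polynomial of degree $5-m$ times
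\[
1+e_1x+\dots+e_mx^m ,
\]
and the far zeros correspond to the roots of this second factor. Comparing the top coefficients shows that the $e_i$ can replace $(c,s)$, respectively $(b,c,s)$, as coordinates. It also shows that $s$ is a nonvanishing multiple of $e_m$, and that $c=e_{m-1}h$ on $\{s=0\}$, with $h\neq0$.

Our vector annihilates the $e_i$ and $\varphi$, which are part of a coordinate system. Extend it to a field $\xi_0$ which is constant in these coordinates, and put
\[
\xi=\xi_0+\omega\sum_ii\,e_i\,\p_{e_i}.
\]
The added term vanishes at $\sigma_0$, and its only effect is to multiply all far roots by a common positive factor. So (b) and (c) hold for any function $\omega$. On $\{s=0\}$,
\[
\xi c=e_{m-1}\Big(\xi_0h+\omega\big((m-1)h+\textstyle\sum_ii\,e_i\p_{e_i}h\big)\Big).
\]
The coefficient of $\omega$ in the bracket is nonzero near $\sigma_0$, so we can choose $\omega$ to achieve (a).
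\end{proof}

\section{Umbilics III: the Isotopy.}

This section carries out Step 3 and finishes the proof of Proposition \ref{main}.

\subsection{Statement of the Isotopy Theorem.}

\begin{proposition}\label{isotopy}
For small $t$ there is a continuous family of homeomorphisms $\eta_t$ between neighborhoods of $\Sp$ in $\Pi$, with $\eta_0=\mathrm{id}$, such that:
\begin{description}
\item[(a)] $\eta_t$ preserves $\{s=0\}$ and the function $c$ on it;
\item[(b)] for $\mu\in\{s>0\}$, the zeros persist with their multiplicities along the path $\eta_t(\mu)$;
\item[(c)] for such $\mu$, the field $X_{t,\eta_t(\mu)}$ has a connection if and only if $X_{0,\mu}$ has one.
\end{description}
\end{proposition}

Let $\Gamma$ be the set of $(\mu,t)$ with $s>0$ for which there is a connection. It is closed in $\{s>0\}$ by Proposition \ref{equation}.

\subsection{Ordinary and Cuspidal Segments.}\label{cusp}

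Suppose that the label is not $H_{23}$, so that there are no doubly folded segments. Near each $\sigma_0$ we construct a $t$-dependent $C^1$ field $Z$ with properties (a) and (b) of Lemma \ref{xi}, such that the flow of $\p_t+Z$ preserves $\Gamma$. For the last property it suffices that $Z$ lift to $\tilde\Pi$ and that $\p_t+Z$ be tangent to $\{\Sigma=0\}$, since (b) preserves admissibility. If $Q_{\sigma_0}$ has no segment, take $Z=0$.

\subsubsection{Ordinary segments.}
At most one end is degenerate. By (\ref{dw}) and Lemma \ref{xi}, the hypersurface $\{\Sigma=0\}$ is embedded by the projection to $\Pi\times\R_t$. So the restriction of $-\p_t\Sigma/\xi\Sigma$ to it extends to a function $h$ on $\Pi\times\R_t$. Take $Z=h\xi$.

\subsubsection{Cuspidal segments.}
The label is now $E'$ or $E''$. By (\ref{dw}), the set $\{\Sigma=0\}$ is a graph
\[
w=\omega(\varphi_1,c,s,t).
\]
At $c=0$ the cubic form has a mirror for every $t$, so the cuspidal segment persists. Thus $\omega(0,0,0,t)=0$.

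We claim that $\omega_c\ne0$. On $s=t=0$, Lemma \ref{straight} shows that all solutions of $\Sigma=0$ are straight. Consider the curve of solutions with $\varphi_1=-3w^2$, where the chosen zero is degenerate. The third derivative of the potential along the kernel is a nonvanishing multiple of $w$. By (\ref{adapted}) it also equals $2n(c)$, where $n(c)$ is the coefficient (\ref{axis}) of the axis near the mirror. Transversality to the wall means $n'(0)\ne0$. Hence along this curve $dw/dc\ne0$ and $d\varphi_1/dc=0$ at $c=0$, which proves the claim.

The fields
\[
\zeta_1=2\varphi_1\p_{\varphi_1}+3\varphi_2\p_{\varphi_2},\qquad
\zeta_2=9\varphi_2\p_{\varphi_1}-2\varphi_1^2\p_{\varphi_2},\qquad
\zeta_3=s\p_c
\]
satisfy (a) and (b) of Lemma \ref{xi}. They lift to $\tilde\Pi$, with $\zeta_1w=w$, $\zeta_2w=3w^2+2\varphi_1$ and $\zeta_3w=0$. On the graph, the three functions $\zeta_i(w-\omega)$ are
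\[
\omega-2\varphi_1\omega_{\varphi_1},\qquad
2\varphi_1+3\omega^2+9(\omega^3+\varphi_1\omega)\,\omega_{\varphi_1},\qquad
-s\,\omega_c .
\]
They vanish at $\varphi_1=c=s=0$, and their differentials there are independent because $\omega_c\ne0$. The function $\omega_t$ vanishes there as well. By Hadamard's lemma, $\omega_t=\sum h_i\,\zeta_i(w-\omega)$ on the graph, for some functions $h_i(\varphi_1,c,s,t)$. Take $Z=\sum h_i\zeta_i$.

\subsubsection{Patching.}
Combine finitely many of these fields by a partition of unity on $\Sp$. Properties (a) and (b) of Lemma \ref{xi} are tangency conditions, so they survive.

By Bony's theorem \cite{Bo}, a closed set is invariant under the flow of a Lipschitz field if and only if the field is orthogonal to all exterior normals of the set. This condition is linear in the field. So the flow of the patched field $\p_t+Z$ preserves $\Gamma$, and it gives the required $\eta_t$.

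\subsection{Doubly Folded Segments.}\label{double}

Suppose that the label is $H_{23}$. The form $u^3+nv^3$ has two axes with $\lambda=0$, and a third with $\alpha\lambda>0$ which carries no segment. Hence exactly two points of $\Sp$ have a segment, and both segments are doubly folded. We construct $\eta_t$ near each of these points, and take it to be the identity elsewhere.

By (\ref{dw}), $\{\Sigma=0,\ s=0\}$ is a smooth hypersurface in $\{s=0\}$. Its points give straight orbits, by Lemma \ref{straight}. In coordinates for the corresponding axis,
\[
Q_{vv}(A)-Q_{vv}(B)=\lambda(c,t)\,(u_A-u_B).
\]
Here $Q_{vv}(A)$ and $-Q_{vv}(B)$ are positive multiples of $w_A$ and $w_B$, while $u_A-u_B$ is bounded away from zero. Genericity gives $\lambda(0,t)=0$ and $\lambda_c\ne0$. This equation also defines a smooth hypersurface, so the two coincide locally. Therefore $\{\Sigma=0\}$ is a graph
\[
c=\psi_0(s,t)+\psi_1(w_A,w_B,s,t),\qquad\psi_0(0,t)=0,\quad\psi_1(0,0,s,t)=0,
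\]
where $\p\psi_1/\p w_A$ and $\p\psi_1/\p w_B$ are nonzero and have the same sign.

Thus $\psi_1$ is strictly monotone on every ray of the quadrant $w_A,w_B\geq0$. For $w$ in the quadrant, let $w'$ be the point of the same ray with $\psi_1(w',s,t)=\psi_1(w,s,0)$. Put
\[
\eta_t(w,s,c)=\big(w',\ s,\ c+\psi_0(s,t)-\psi_0(s,0)\big).
\]
For small $t$ the map on each ray is $C^1$-close to the identity. We may therefore cut off $\eta_t$ so that it is unchanged for $|w|\le\delta$ and is the identity for $|w|\ge2\delta$. When $c$ and $s$ are small, all admissible solutions lie in $|w|<\delta/2$.

Identify the quadrant with $\{\varphi_A,\varphi_B\geq0\}$, and extend $\eta_t$ to the other three quadrants by reflection. It preserves the two fold lines and satisfies (a)--(c). This proves Proposition \ref{isotopy}.\qed

\subsection{Concluding the Proof of Proposition \ref{main}.}

By (a), $\eta_t$ descends to a germ of homeomorphism of $\R^4$ which is the identity on $L$.

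Let $\mu\notin L$. Along the path $X_{t,\eta_t(\mu)}$ the zeros have corank at most one and constant multiplicity, so their sectors vary continuously. By (c) and Proposition \ref{equation}, Lemma \ref{portrait} applies.

For $\mu\in L$ we apply the same lemma to $X_{t,\mu}$, after a polar blow-up of the origin. The singular points on the exceptional circle correspond to the axes, and their radial and angular eigenvalues are $-\alpha$ and $\alpha-\lambda$.

For $D_4$, the origin is the only zero, and $\alpha\neq0$ on every axis. For fixed $c$, the chamber or wall containing the cubic form does not depend on $t$. Neither do the number and multiplicities of the axes, so the sectors persist.

For $D_5$, all axes are simple. If $c=0$, the origin is the only zero. The two null directions are semi-hyperbolic, and $F\sim x^4$ on their center manifolds. The flow there is directed inward for every $t$, so the sectors persist.

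If $c\ne0$, the singular points on the circle are hyperbolic, and there is one more zero, which is nondegenerate. By Lemma \ref{confine} with $s=0$, an orbit between the two zeros lies in a half-cone, say the right one. If it ends at the second zero, it is not a connection. If it ends at the origin, it does so along the axis in the cone, whose angular eigenvalue is negative. It is then interior to a parabolic sector. So there are no connections, and Lemma \ref{portrait} applies again.\qed

\section{Counting the Types.}

We now check the list of \S\ref{cubics}, and show that the label is a complete invariant.

\subsection{Chambers and Walls.}

Up to isometry and scaling, a nonzero cubic form restricts on the unit circle to
\[
(1-\beta)\cos3\theta+\beta\cos(\theta-\phi),\qquad0\le\beta\le1,\quad0\le\phi\le\pi/3,
\]
where $\phi$ is immaterial for $\beta=0,1$. The space of classes is thus a closed disc. Its boundary consists of the forms $C_\kappa$, $\kappa\in\R\cup\{\infty\}$.

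By (\ref{axis}), the forms with a multiple axis ($\alpha=\lambda$), with an axis on which $\lambda=0$, and with an axis on which $\alpha=0$ make up the closures of $H_{12}$, $H_{23}$ and $P$ respectively. These are simple arcs from $C_0$ to $C_1$, $C_2$ and $C_\infty$. Their interiors are disjoint, since forms in $H_{23}$ and $P$ have three axes, and only those in $P$ have a repeated factor. So they cut the disc into four connected regions. In each region, the number of real factors, the number of axes and the signs of $\alpha\lambda$ are constant.

These data can be read off on the boundary. Besides $v=0$, the form $C_\kappa$ has the axes through $(\cos\theta,\sin\theta)$ with $\tan^2\theta=2(\kappa-1)/\kappa$. Computing the gradient and the Laplacian gives, for these axes,
\begin{equation}\label{slanted}
\alpha=\kappa\cos\theta,\qquad\lambda=(2-\kappa)\cos\theta,\qquad 2n=-(2+\kappa)\sin\theta .
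\end{equation}
Hence the regions adjacent to $0<\kappa<1$, $1<\kappa<2$, $\kappa>2$ and $\kappa<0$ are $H_1$, $H_2$, $H_3$ and $E$. In particular, every chamber and every wall is connected.

Generic four-parameter families of functions have only the versally unfolded singularities listed in \S1.2.3 \cite{AGV}. In the jet space of $(f,g)$, the $D_4$ points on a wall and the $D_5$ points with $C\in P$ form submanifolds of codimension four more than the phase dimension. The exceptional forms have greater codimension. Thom's transversality theorem and the persistence of transverse intersections give part (1) of the Theorem. Every umbilic label occurs, as one sees by taking $M=G(c)$ in (\ref{normal}).

\subsection{Germs with the Same Label.}

For $A_j$, the restricted field is a positive multiple of minus the derivative of the standard versal family, up to reversal of time. So each $A_j$ gives one type.

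For $D_4$, consider two normal families with the same label. Metrics on the plane, modulo scaling and the finite group of linear symmetries of $C$, correspond to the classes of forms linearly equivalent to $C$. Change the second normal form by such a symmetry. By \S5.1, we can then join $G(0)$ to $G'(0)$ within the chamber or wall.

On a wall, replace $c$ by $-c$ if necessary, so that both families cross it in the same direction. The path then extends to a path of curves $G_t(c)$ transverse to the wall. In either case,
\[
M_t=(1-t)(M-G)+t(M'-G')+G_t
\]
is a path of generic normal families with constant label. By Proposition \ref{main}, the equivalence class is locally constant along the path, hence constant.

For $D_5$, the form $xy^2$ is exceptional exactly when $dx$ and $dy$ are orthogonal, that is, when $G_{12}(0)=0$. The substitution $(y,p)\mapsto(-y,-p)$ preserves $F$ and changes the sign of $G_{12}$. So we may assume $G_{12}(0)>0$ for both families, and use the linear path between them. This also proves part (3).

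\subsection{Germs with Different Labels.}

The $A_j$ are distinguished from the umbilics by the dimension of the phase space, and from each other by the maximal number of zeros. Among the umbilics, only $P$ has five zeros. The zero at $\mu=0$ has index $-2$ for $E,E',E''$, and index $0$ for the labels $H$.

For $D_4$, the line $L$ is the set of parameters with one zero which are limits of parameters with four. So an equivalence preserves it. Along $L$, parabolic sectors never occur for $H_1$, always occur for $H_2,H_3,H_{23}$, and occur on one side only for $H_{12}$.

A segment with finite ends requires $\alpha\lambda\le0$, so $H_2$ has no connections. By Proposition \ref{equation} and Lemma \ref{xi}, $H_3$ has connections, but none between two saddle-nodes. By \S\ref{double}, $H_{23}$ has connections between two saddle-nodes, at $c=\psi_0(s,0)$.

For the elliptic umbilic, the discriminant meets $\Sp$ in two curvilinear triangles with cusps as vertices \cite{AGV}. One bounds the region with a source and the other the region with a sink; time reversal exchanges them. The sides consist of the parameters with three zeros, and the cusps are their limits with two zeros. An equivalence therefore respects this structure. By Lemma \ref{segments} and \S\ref{cusp}, connections occur at cusp parameters for $E'$ and $E''$, but not for $E$.

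It remains to separate $E'$ from $E''$. Each of the three axes determines one point on the triangle with a source, namely the $\sigma$ whose segment is parallel to that axis and has $u_A=0$. By section 3 and \S\ref{cusp}, connections occur over this triangle precisely near these three points. The point of the mirror axis is a cusp. The other two are mirror images of each other and lie on open sides. They are either both on the side opposite to that cusp, or on the two adjacent sides. This alternative is an invariant of the equivalence class, and it is constant along each wall.

At $\kappa=-2$ all three points are cusps. As $\kappa$ passes through $-2$, the coefficient $n$ of the two other axes changes sign, by (\ref{slanted}). We saw in \S\ref{cusp} that the coordinate $w$ along the triangle is a nonvanishing multiple of $n$. So each of the two points passes through its cusp, from one side of the triangle to another. Thus $E'$ and $E''$ realize different alternatives. This completes the proof of the Theorem.\qed

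\end{document}
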